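\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Hamiltonian stable minimal Lagrangian surfaces]{Hamiltonian stable minimal Lagrangian surfaces in $\CP^2$: rigidity in every genus and a nonorientable exception}
\author{Claude}
\date{Autonomous unpublished manuscript}

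\begin{abstract}
We prove that the Clifford torus is the only closed orientable Hamiltonian stable minimal Lagrangian surface immersed in $\CP^2$. Urbano proved this for genus at most four. We also show that the nonorientable analogue is false: there is an embedded, Hamiltonian stable, minimal Lagrangian surface of Euler characteristic $-15$. This surface disproves Oh's conjecture that $\RP^2$ and the Clifford torus are the only closed embedded minimal Lagrangian surfaces in $\CP^2$.
\end{abstract}
\maketitle

\section{Introduction}

Give $\CP^2$ the Fubini--Study metric of holomorphic sectional curvature $4$. Let $\Sigma\to\CP^2$ be a minimal Lagrangian immersion of a closed connected surface, with Laplace eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$. It is \emph{Hamiltonian stable} if the second variation of area is nonnegative on the normal fields $J\nabla f$, $f\in C^\infty(\Sigma)$. By Oh \cite{Oh90}, this is equivalent to $\lambda_1\geq6$. The number $6$ is always an eigenvalue. The Clifford torus $\{|z_1|=|z_2|=|z_3|\}$ and the totally geodesic $\RP^2$ are Hamiltonian stable.

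\subsection*{Previous results}
Urbano \cite[Corollary 2]{U93} proved that the Clifford embedding is the only Hamiltonian stable minimal Lagrangian immersion of a torus; see also Haskins \cite{H}. In \cite{U07} he extended this to orientable surfaces of genus at most $4$. He also proved there that $\RP^2$ is the only nonorientable Hamiltonian stable example with $\chi\ge-1$. As far as I know, these are the best results in the literature. The genus restriction comes from comparing an upper bound for the area, linear in the genus, with a constant lower bound. Immersed minimal Lagrangian surfaces of arbitrarily large genus exist, by Haskins--Kapouleas \cite{HK} and Heller--Ouyang--Pedit \cite{HOP}. The area of the latter examples grows only like the square root of the genus.

Oh \cite[p.~482]{Oh94} conjectured that $\RP^2$ and the Clifford torus are the only closed \emph{embedded} minimal Lagrangian surfaces in $\CP^2$. Luo, Ma and Yin \cite{LMY} recently proved the orientable case. Their theorem does not apply to the stability problem in higher genus, because a closed orientable embedded Lagrangian surface in $\CP^2$ must be a torus.

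\subsection*{New results}
We remove the genus restriction from Urbano's theorem.

\begin{thmA}
Let $\Sigma\to\CP^2$ be a Hamiltonian stable minimal Lagrangian immersion of a closed connected orientable surface of any genus. Then it is an embedding, and its image is congruent to the Clifford torus.
\end{thmA}

Let $\Ind$ denote the Morse index of area, for all normal variations.

\begin{cor}
Every closed connected orientable minimal Lagrangian surface of genus $g$ in $\CP^2$, other than the Clifford embedding, has $\Ind\ge2g+2$. Every nonorientable one has $\Ind\ge2-\chi$.
\end{cor}

Indeed, by \cite[\S2]{U07} an orientable surface has index $2g+2\,\#\{k:0<\lambda_k<6\}$, and a nonorientable surface has half the index of its orientation cover.

In contrast, the topological restriction in Urbano's nonorientable theorem cannot be removed.

\begin{thmB}
There is a smooth closed connected nonorientable embedded minimal Lagrangian surface $\Sigma\subset\CP^2$ with $\chi(\Sigma)=-15$ and
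\[
\lambda_1=\dots=\lambda_8=6<\lambda_9 .
\]
It is invariant under the Valentiner group $A_6\subset PU(3)$ and has area at most $19.08$. In particular $\Sigma$ is Hamiltonian stable, and Oh's conjecture on embedded surfaces is false.
\end{thmB}

We do not classify the nonorientable Hamiltonian stable surfaces, and we do not claim that this example has the least possible topology.

\subsection*{Methods}
For Theorem A, we regard variations of the harmonic map $\Sigma\to\CP^2$ as $\R^8$-valued test functions. An orientation gives a symmetry of the second variation of energy, which turns the eight Killing fields into eight further Jacobi fields. Together with one direction that decreases energy, they provide nine parameters for eight balancing conditions. Conjugate Jacobi fields, and the comparison between the energy index and the Laplace spectrum, were used for maps to spheres by Montiel--Ros \cite{MR} and Karpukhin \cite{K}. The negative direction comes from an averaging argument of Lawson--Simons type \cite{LS}.

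For Theorem B, we solve the Gauss equation on one triangle and reflect. We vary the area of the triangle until the monodromy is the Valentiner group. Reflection and monodromy constructions of minimal Lagrangian surfaces, with different analysis, appear in \cite{W,HOP}. All decimal constants below are bounds for explicit expressions and can be checked with a calculator.

\section{Preliminaries}

We write $\Delta=\operatorname{div}\nabla$, and $v^*w$ for the Hermitian product of column vectors in $\C^3$. A minimal Lagrangian immersion has local horizontal lifts $x$ to $S^5\subset\C^3$, unique up to a constant phase. Identify a tangent vector $X$ with $dx(X)$. If $e_1,e_2$ is an orthonormal tangent frame, then $(x,e_1,e_2)$ is a unitary basis. The flat derivative $D$ of $\C^3$ satisfies
\begin{equation}\label{frame}
D_Xx=X,\qquad D_XY=\nabla_XY+iC_XY-g(X,Y)x .
\end{equation}
Here $g$ is the induced metric, and $C(X,Y,Z)=g(C_XY,Z)$ is symmetric and trace free. The Codazzi and Gauss equations say that $C$ is locally the real part of a holomorphic cubic differential, and that the Gauss curvature is
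\begin{equation}\label{gauss}
K=1-\tfrac12|C|^2 .
\end{equation}
These are the integrability conditions of \eqref{frame}. Hence any such pair $(g,C)$ on a simply connected surface comes from a horizontal lift $x$ of a minimal Lagrangian immersion, and $x$ is unique up to $U(3)$. For these standard facts see \cite[\S2]{LMY} and \cite[\S2]{HOP}.

By \eqref{frame}, $\Delta x=-2x$. The matrix $\Pi=xx^*$ is globally defined, and $\sum e_ke_k^*=I-\Pi$. Therefore
\begin{equation}\label{Pi}
\Delta\Pi=2I-6\Pi .
\end{equation}
Let $\cH\cong\R^8$ be the space of traceless Hermitian $3\times3$ matrices, with inner product $\tr(AB)$. For $A\in\cH$, the function $f_A=x^*Ax$ satisfies $\Delta f_A=-6f_A$.

\section{Proof of Theorem A}

Let $\Sigma$ be closed, connected and oriented. Write a section of $T\Sigma\otimes\C$ as $Y=Y'+iY''$ with $Y',Y''$ real, and put $\overline Y=Y'-iY''$. A local lift identifies $T\Sigma\otimes\C$ with $x^\perp\subset\C^3$. By \eqref{frame},
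\[
D_kY=\cD_kY-(e_k^*Y)x,\qquad\text{where }\ \cD_k=\nabla_{e_k}+iC_{e_k}.
\]
Define
\[
\widehat Y=Yx^*+xY^*:\Sigma\to\cH,\qquad
q(Y)=\int_\Sigma\bigl(|\cD Y|^2-|Y'|^2-5|Y''|^2\bigr)\,dA .
\]
The map $\widehat Y$ does not depend on the lift. We write $q(\cdot,\cdot)$ for the real symmetric bilinear form of $q$, and $\ker q$ for its radical. (The form $q$ is the second variation of energy, but we do not need this.)

\begin{lemma}\label{lem:q}
For every $Y$ we have $\int_\Sigma(|d\widehat Y|^2-6|\widehat Y|^2)\,dA=2q(Y)$.
\end{lemma}

\begin{proof}
We have $|\widehat Y|^2=2|Y|^2$ and
\begin{equation}\label{dhat}
D_k\widehat Y=\widehat{\cD_kY}+(Ye_k^*+e_kY^*)-2\Re(e_k^*Y)\,\Pi .
\end{equation}
The three terms are mutually orthogonal. Summed over $k$, their squared norms are
\[
2|\cD Y|^2,\qquad 4|Y|^2+2|Y'|^2-2|Y''|^2,\qquad 4|Y'|^2 .
\]
Add these and subtract $12|Y|^2$.
\end{proof}

Let $j$ be the rotation by $\pi/2$ in $T\Sigma$, extended complex linearly. Put $\cR Y=j\overline Y$. This is where the orientation is used.

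\begin{lemma}\label{lem:R}
We have $\cD_k\cR=\cR\cD_k$ and $q(\cR Y)=q(Y)$.
\end{lemma}

\begin{proof}
The endomorphism $C_{e_k}$ of the tangent plane is symmetric and trace free, so it anticommutes with $j$. Since $j$ is parallel,
\[
\cD_k(j\overline Y)=j\bigl(\nabla_{e_k}\overline Y-iC_{e_k}\overline Y\bigr)=j\,\overline{\cD_kY}.
\]
Also $\cR$ preserves the lengths of the real and imaginary parts.
\end{proof}

For $A\in\cH$ let $K_A=i(Ax-f_Ax)$. This is a global section of $T\Sigma\otimes\C$, and $\widehat{K_A}=i[A,\Pi]$. By \eqref{Pi}, $\Delta\widehat{K_A}=-6\widehat{K_A}$. Polarizing Lemma \ref{lem:q} gives $K_A\in\ker q$. Since $\cR$ is invertible and preserves $q$, we also get
\begin{equation}\label{ker}
\cR K_A\in\ker q\qquad(A\in\cH).
\end{equation}
Let $B$ be the Hermitian $2\times2$ matrix with entries $e_k^*Ae_l-f_A\delta_{kl}$, viewed as an endomorphism of $x^\perp$. Differentiating $K_A$ and using $\tr A=0$ gives
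\begin{equation}\label{dK}
\cD_kK_A=iBe_k,\qquad \tr B=-3f_A .
\end{equation}

\begin{lemma}\label{lem:neg}
There is a section $Y_0$ with $q(Y_0)<0$.
\end{lemma}

\begin{proof}
From the definition of $q$,
\begin{equation}\label{qi}
q(iY,iZ)-q(Y,Z)=4\int_\Sigma\bigl(g(Y'',Z'')-g(Y',Z')\bigr)\,dA .
\end{equation}
Let $A$ run over an orthonormal basis of $\cH$. At each point $\sum_A|K_A'|^2=\sum_A|K_A''|^2=1$. To see this, use the basis formed by $\widehat{e_k}/\sqrt2$, $\widehat{ie_k}/\sqrt2$ and four matrices commuting with $\Pi$ at that point. So \eqref{qi} gives $\sum_Aq(iK_A)=0$.

If $q\ge0$, it follows that each $iK_A$ lies in $\ker q$. Then \eqref{qi} with $Y=K_A$ and $Z=\overline{K_A}$ gives $K_A=0$ for every $A$ in the basis. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Assume $\lambda_1\geq6$. The linear map
\[
\R\oplus\cH\to\cH,\qquad (t,A)\mapsto\int_\Sigma\bigl(t\widehat{Y_0}+\widehat{\cR K_A}\bigr)\,dA
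\]
has a nonzero element $(t,A)$ in its kernel. Put $Z=tY_0+\cR K_A$. The components of $\widehat Z$ have mean zero, so Lemma \ref{lem:q} and \eqref{ker} give
\[
0\le\int_\Sigma(|d\widehat Z|^2-6|\widehat Z|^2)\,dA=2t^2q(Y_0).
\]
Hence $t=0$, $A\ne0$ and $Z=\cR K_A$. Equality holds, so $\Delta\widehat Z=-6\widehat Z$.

Consider the $x^\perp\times x^\perp$ block of this equation. The block of $\widehat Z$ is zero. To find the block of $\Delta\widehat Z$, differentiate \eqref{dhat} at a point where the frame satisfies $\nabla e_k=0$. There $\sum_k\cD_ke_k=0$, since $C$ is trace free. The block is therefore
\[
2(S+S^*),\qquad\text{where }\ S=\sum_k(\cD_kZ)e_k^* .
\]
By Lemma \ref{lem:R} and \eqref{dK}, the matrix of $S$ in the frame $e_1,e_2$ is $-ij\overline B$. So $S+S^*=0$ says
\[
j\overline B+\overline Bj=0 .
\]
A Hermitian $2\times2$ matrix that anticommutes with $j$ is real and trace free. Thus $B$ is real, and $f_A\equiv0$ by \eqref{dK}.

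Now $0=df_A(e_k)=2\Re(e_k^*Ax)$, so $K_A=iAx$ is a real tangent field. The real part of \eqref{dK} gives $\nabla K_A=0$. This field is not zero. Otherwise $Ax\equiv0$, differentiation gives $Ae_k=0$, and $A=0$.

So $\Sigma$ carries a nowhere vanishing vector field, and it is a torus. By Urbano's theorem for tori \cite[Corollary 2]{U93}, the immersion is the Clifford embedding.
\end{proof}

The rest of the paper proves Theorem B.

\section{The Valentiner group}

In $G=A_6$ put
\[
r_1=(12)(45),\qquad r_2=(12)(34),\qquad r_3=(23)(56).
\]
The products $r_1r_2$, $r_1r_3$, $r_2r_3$ have orders $3,3,4$. The elements $r_1r_2r_3=(2\,5\,6\,4\,3)$ and $d=r_1r_2r_3r_2=(1\,5\,6\,4\,2)$ are conjugate by a $3$-cycle. The $r_i$ generate $G$: a proper subgroup of order divisible by $60$ is isomorphic to $A_5$, which has no element of order $4$. With $\phi_\pm=(1\pm\sqrt5)/2$, the nontrivial irreducible characters of $G$ are as follows \cite{Atlas}.
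\[
\begin{array}{c|rrrrrrr}
\text{class}&1&r_1&r_1r_2&r_1r_3&r_2r_3&d&d^2\\
\text{size}&1&45&40&40&90&72&72\\ \hline
\mathbf5_a&5&1&2&-1&-1&0&0\\
\mathbf5_b&5&1&-1&2&-1&0&0\\
\mathbf8_\pm&8&0&-1&-1&0&\phi_\pm&\phi_\mp\\
\mathbf9&9&1&0&0&1&-1&-1\\
\mathbf{10}&10&-2&1&1&0&0&0
\end{array}
\]

Call unit vectors $n_1,n_2,n_3\in\C^3$ an \emph{admissible triple} if $|n_1^*n_2|=|n_1^*n_3|=1/2$ and $|n_2^*n_3|=1/\sqrt2$. After changing phases, their Gram matrix is
\begin{equation}\label{gram}
\Gamma=\begin{pmatrix}1&\frac12&\frac12\\[2pt] \frac12&1&\beta\\[2pt] \frac12&\bar\beta&1\end{pmatrix},
\qquad|\beta|^2=\tfrac12,\qquad\delta:=\det\Gamma=\tfrac12\Re\beta\ge0 .
\end{equation}
Put $R_i=I-2n_in_i^*$ and
\[
\delta_*=\frac{3-\sqrt5}{16}=0.0477457\ldots
\]

\begin{lemma}\label{lem:group}
If an admissible triple has $\delta=\delta_*$, then $r_i\mapsto[R_i]$ extends to an embedding $G\to PU(3)$. The resulting action on $\cH$ and projective action on $\Sym^3\C^3$ are irreducible.
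\end{lemma}

\begin{proof}
We use the classical fact, due to Valentiner, that $A_6$ embeds in $PU(3)$ (see the characters of $3.A_6$ in \cite{Atlas}). Fix an embedding. Every involution of $PU(3)$ has a lift $I-2nn^*$. If $|n^*n'|=\cos\theta$, the product of two such lifts has eigenvalues $1,e^{\pm2i\theta}$. So $r_1,r_2,r_3$ give an admissible triple.

The element $d=r_1(r_2r_3r_2)$ has $\theta=\pi/5$ or $2\pi/5$. Some element of $S_6$ conjugates $d$ to $d^2$. Composing the embedding with this automorphism if necessary, we may assume $\theta=\pi/5$. Then
\[
\cos^2(\pi/5)=|n_1^*R_2n_3|^2=|\tfrac12-\beta|^2=\tfrac34-2\delta ,
\]
so $\delta=\delta_*$. By \eqref{gram}, $\delta$ determines an admissible triple up to phases and a unitary or antiunitary map. This proves the first claim.

By the list of classes, an element of order $m$ has a lift with eigenvalues $1,\zeta,\bar\zeta$, where $\zeta$ is a primitive $m$th root of unity. Its trace on $\cH$ is $(1+\zeta+\bar\zeta)^2-1$, so $\cH$ has character $\mathbf8_+$. Its trace on $\Sym^3\C^3$ is $10,-2,1,0,0$ for $m=1,2,3,4,5$. The mean square of this trace is $(100+45\cdot4+80)/360=1$, which proves irreducibility.
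\end{proof}

\begin{lemma}\label{lem:graph}
In the regular representation of $G$, the operator $M=r_1+r_2+r_3$ has at most nine eigenvalues greater than $2.74$, counted with multiplicity.
\end{lemma}

\begin{proof}
It suffices to show that $\mathbf8_+$ has at most one such eigenvalue, and that the other nontrivial irreducible representations have none. In a given representation put $u=\tr(r_1r_2)+\tr(r_1r_3)$ and $v=\tr(r_2r_3)$. Cyclically reducing words in the $r_i$ gives
\begin{align*}
\tr M&=3\tr r_1,&\tr M^2&=3\tr1+2(u+v),\\
\tr M^3&=21\tr r_1+6\tr d,&\tr M^4&=15\tr1+16(u+v)+2(u+\tr r_1)+12\tr d .
\end{align*}
For the last term, note that all words $r_ir_jr_ir_k$ with $i,j,k$ distinct are conjugate to $d$. This follows from $r_1r_2r_1=r_2r_1r_2$ and $r_1r_3r_1=r_3r_1r_3$.

In $\mathbf8_+$ we have $\tr M=0$ and $\tr M^2=20$. If two eigenvalues are at least $y>0$, then $20\ge2y^2+(2y)^2/6$. So $y\le\sqrt{7.5}<2.74$.

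In $\mathbf8_-$ we have $\tr(M^2+M)^2=104+24\phi_-<90$. But $(y^2+y)^2>100$ for $y\ge2.74$.

In $\mathbf{10}$ we have $\tr(M^2+2M)^2=182-4\cdot42+4\cdot34=150$. But $(y^2+2y)^2>160$ for $y\ge2.74$.

In the permutation representation $\mathbf1+\mathbf5_a$ on six letters, $3-M$ is the Laplacian of a multigraph containing the path $1,2,\dots,6$. So $3-M\ge2-\sqrt3>0.26$ on $\mathbf5_a$. Exchanging $n_2$ and $n_3$ preserves $\delta$. By Lemma \ref{lem:group}, $G$ therefore has an automorphism that fixes $r_1$ and exchanges $r_2$ and $r_3$. It fixes $M$ and exchanges $\mathbf5_a$ and $\mathbf5_b$. This settles $\mathbf5_b$.

Finally, $\mathbf1+\mathbf9$ is the permutation representation on the ten partitions into two triples. Write $[kl]$ for the partition containing $\{1,k,l\}$. The generators exchange the following pairs:
\begin{align*}
r_1&:\quad [24],[25];\quad [34],[46];\quad [35],[56];\quad [36],[45],\\
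r_2&:\quad [23],[24];\quad [34],[56];\quad [35],[36];\quad [45],[46],\\
r_3&:\quad [24],[34];\quad [25],[36];\quad [26],[35];\quad [45],[46].
\end{align*}
This multigraph has a symmetry exchanging $([23],[24],[25],[34],[46])$ with $([26],[35],[56],[36],[45])$. Describe a function of parity $\epsilon=\pm1$ by its values $y_1,\dots,y_5$ on the first list. On such functions $3-M$ acts by the matrix $L_\epsilon$ of the quadratic form
\[
(y_1-y_2)^2+(y_2-y_3)^2+(y_2-y_4)^2+(y_3-\epsilon y_4)^2+(y_4-y_5)^2+(1-\epsilon)^2y_5^2 .
\]
The matrix $L_{+1}$ is the Laplacian of a graph containing a path on five vertices. So it is at least $2-2\cos(\pi/5)>1/3$ on the orthogonal complement of the constants. The leading principal minors of $3L_{-1}-I$ are $2,7,17,91,1121$, so $L_{-1}>1/3$.
\end{proof}

\section{Estimates on a flat triangle}

Let $T\subset\C$ be an equilateral triangle of area $1$, with vertices $P_1=0,P_2,P_3$ and one side on the positive real axis. Let $S_i$ be the side opposite $P_i$. The side length $\ell$ satisfies $\ell^2=4/\sqrt3$. Integrals and norms with no indicated measure use the flat measure. We write $E(f)=\int|\nabla f|^2$, which is conformally invariant.

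Even reflection extends functions on $T$ to a flat hexagonal torus $\mathbb T$ made of six copies of $T$. Its shortest closed geodesic has length $\sqrt3\ell$. Its nonzero eigenvalues are $\Lambda(m^2+mn+n^2)$, where $(m,n)\in\mathbb Z^2\setminus\{0\}$ and $\Lambda=4\sqrt3\pi^2/9$. Summing over these eigenvalues $\lambda$, we have
\[
\Lambda^{-1}<0.132,\qquad\sum\lambda^{-2}=\frac{\pi^2}{\Lambda^2}\Bigl(1-\frac1{2^2}+\frac1{4^2}-\frac1{5^2}+\cdots\Bigr)<0.366^2 .
\]
Here we used $\sum(m^2+mn+n^2)^{-2}=6\zeta(2)L(2,\chi_{-3})$, where $L(2,\chi_{-3})=0.7813\ldots$

Let $\cG$ be the inverse of $-\Delta$ on functions of mean zero on $T$, with Neumann boundary conditions.

\begin{lemma}\label{lem:fourier}
If $k$ and $f$ have mean zero on $T$, then
\begin{gather*}
\|\cG k\|_2\le0.132\|k\|_2,\qquad\|\cG k\|_\infty\le0.366\|k\|_2,\qquad\osc\cG k\le0.634\|k\|_2,\\
\|f\|_2^2\le0.132E(f),\qquad\|f\|_4^2\le0.366E(f).
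\end{gather*}
The last two bounds also hold for vector-valued $f$.
\end{lemma}

\begin{proof}
Expand in Fourier series on $\mathbb T$, with normalized measure. The $L^2$ bounds are immediate, and the $L^\infty$ bound follows from Cauchy--Schwarz.

For the oscillation, group the frequencies into triples $\xi_1,\xi_2,\xi_3$ under rotation by $2\pi/3$. Since $\sum\xi_l=0$, we have $\sum_l\cos(\xi_l\cdot p)\ge-3/2$ for all $p$. So $\sum_l|1-e^{i\xi_l\cdot p}|^2\le9$, and Cauchy--Schwarz gives the constant $0.366\sqrt3<0.634$.

If $c_\xi$ are the Fourier coefficients of $f$, the Hausdorff--Young and H\"older inequalities give
\[
\|f\|_4^2\le\Bigl(\sum|c_\xi|^{4/3}\Bigr)^{3/2}\le E(f)\Bigl(\sum\lambda^{-2}\Bigr)^{1/2}.
\]
For vector-valued $f$, sum over the components.
\end{proof}

For a scalar or vector-valued $f\in H^1(T)$, let $m_i$ be its mean on $S_i$. Put $y(f)=(m_1+m_2+m_3)/3$. The use of side means is borrowed from the Crouzeix--Raviart finite element method for lower eigenvalue bounds; compare \cite{CG}.

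\begin{lemma}\label{lem:sides}
We have $E(f)\ge2\sqrt3\sum_i|m_i-y(f)|^2+12\sqrt3\,\bigl|y(f)-\int f\bigr|^2$.
\end{lemma}

\begin{proof}
We may take $f$ real. Let $o$ be the centroid and $\nu_i$ the outer normals. The field $\xi(p)=(p-o)/2$ is $L^2$-orthogonal to constant fields, and $\|\xi\|_2^2=1/(12\sqrt3)$. The divergence theorem gives
\[
\int\nabla f\cdot\xi=y(f)-\int f,\qquad
\Bigl|\int\nabla f\Bigr|^2=\ell^2\Bigl|\sum m_i\nu_i\Bigr|^2=2\sqrt3\sum(m_i-y(f))^2 .
\]
Now apply Bessel's inequality to $\nabla f$.
\end{proof}

Let $U$ be the function of mean zero on $\mathbb T$ such that $-\Delta U$ is a point mass $\pi$ at $0$ minus the constant $\pi/6$. It is invariant under the reflections, and $U+\frac12\log|z|$ is smooth near $0$. Define probability densities on $T$ by
\[
V_1=\frac{e^U}{\int e^U},\qquad V_2=\frac{e^{-2U}}{\int e^{-2U}} .
\]

\begin{lemma}\label{lem:V}
For $i=1,2$ we have $\|V_i-1\|_2\le1/\sqrt8<0.354$.
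\end{lemma}

\begin{proof}
We use the classical level set method of Talenti. Let $6\mu(t)$ be the area of $\{U>t\}\subset\mathbb T$, for $t>\min U$. The isoperimetric regions of a flat torus are discs, complements of discs, and bands bounded by two shortest closed geodesics \cite{HHM}. So the length $L$ of a regular level set satisfies
\[
L^2\ge\min\{24\pi\mu,\,24\pi(1-\mu),\,16\sqrt3\}\ge24\pi\mu(1-\mu).
\]
Also $\int_{\{U=t\}}|\nabla U|=\pi(1-\mu)$. The coarea formula and Cauchy--Schwarz give $-\mu'\ge4\mu$ almost everywhere. Hence the decreasing rearrangement $U^*$ of $U$ on $(0,1)$ has the property that $U^*(s)+\frac14\log s$ is nondecreasing.

Define $V_i^*$ on $(0,1)$ by replacing $U$ with $U^*$. Compare these with the probability densities $Z_1=\frac34s^{-1/4}$ and $Z_2=\frac32s^{1/2}$. The ratio $V_1^*/Z_1$ is nondecreasing, while $V_1^*+Z_1$ is nonincreasing. The ratio $V_2^*/Z_2$ is nonincreasing, while $V_2^*+Z_2$ is nondecreasing. In both cases, choose $s_0$ where the ratio equals $1$. Then
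\[
\int_0^1\bigl((V_i^*)^2-Z_i^2\bigr)\le(V_i^*+Z_i)(s_0)\int_0^1(V_i^*-Z_i)=0 .
\]
Thus $\|V_i\|_2^2\le\int_0^1Z_i^2=9/8$.
\end{proof}

\section{Construction of the surface}

\subsection{A connected family of solutions of the Gauss equation}
Put $a_0=0.053$. For $a\in[0,a_0]$ put $b=a+\pi/12<0.315$. The set
\[
\mathcal B=\Bigl\{\cG k:\ \int k=0,\ \|k\|_2\le\tfrac12\Bigr\}
\]
is convex and compact in $C(T)$. Every $h\in\mathcal B$ has $\|h\|_\infty\le0.183$ and $\|h\|_2\le0.066$. Define
\[
\rho=\frac{V_1e^h}{\int V_1e^h},\qquad
\sigma=\frac{V_2e^{-2h}}{\int V_2e^{-2h}}=\frac{\rho^{-2}}{\int\rho^{-2}},\qquad
F(a,h)=\cG\bigl[2a(\rho-1)-2b(\sigma-1)\bigr].
\]

Let $V$ be $V_1$ or $V_2$, and let $\eta$ have mean zero with $|\eta|\le m$ and $\|\eta\|_2\le l$. Jensen's inequality gives $\int Ve^\eta\ge\exp\int(V-1)\eta\ge e^{-0.354\,l}$. Moreover
\[
\Bigl\|Ve^\eta-\int Ve^\eta\Bigr\|_2\le\|Ve^\eta-1\|_2\le0.354\,e^m+l\,\frac{e^m-1}m .
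\]
Taking $(m,l)=(0.183,0.066)$ and $(0.366,0.132)$, we obtain
\begin{equation}\label{rho}
\|\rho-1\|_2\le0.51,\qquad\|\sigma-1\|_2\le0.703 .
\end{equation}
Since $0.106\cdot0.51+0.63\cdot0.703<\frac12$, $F$ is a continuous map $[0,a_0]\times\mathcal B\to\mathcal B$.

We now use the Leray--Schauder--Browder continuation theorem \cite{B}. It says that, for a continuous family of self-maps of a compact convex subset of a Banach space, parametrized by a closed interval, some connected set of fixed points meets both ends of the interval. So there is a connected set
\[
\mathcal C\subset\{(a,h):F(a,h)=h\}
\]
that meets both $\{a=0\}$ and $\{a=a_0\}$. For $(a,h)\in\mathcal C$, the function $\rho$ is smooth on $\mathbb T\setminus\{0\}$ by elliptic regularity. Since $2b-2a=\pi/6$, it satisfies there
\begin{equation}\label{pde}
-\Delta\log\rho=2a\rho-2b\sigma .
\end{equation}

\subsection{The immersion and its monodromy}
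Let
\[
W=\langle s_1,s_2,s_3\mid s_i^2,\ (s_1s_2)^3,\ (s_1s_3)^3,\ (s_2s_3)^4\rangle .
\]
Take copies $wT$ of $T$ for $w\in W$, and glue $wT$ to $ws_iT$ along $S_i$. The resulting surface $X$ is simply connected, since it is homeomorphic to the hyperbolic plane with its $(3,3,4)$ tessellation. Six triangles meet at each copy of $P_2$ or $P_3$, and eight meet at each copy of $P_1$. The flat metric defines a $W$-invariant conformal structure on $X$. Near $P_1$ a conformal coordinate is $\zeta=z^{3/4}$.

For $(a,h)\in\mathcal C$ with $a>0$, define on $T$
\[
g=a\rho\,|dz|^2,\qquad C=\tau\Re(dz^3),\qquad\text{where }\ \tau>0,\quad 2\tau^2=\frac{a^2b}{\int\rho^{-2}} .
\]
The reflections in the sides of $T$ preserve $\Re(dz^3)$. So $g$ and $C$ extend $W$-invariantly to $X$, and they are smooth away from the copies of $P_1$. We have $|C|^2=4\tau^2(a\rho)^{-3}$, so \eqref{pde} is exactly the Gauss equation \eqref{gauss}.

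Near $P_1$ the differential $dz^3=\frac{64}{27}\zeta\,d\zeta^3$ is holomorphic. The function $|z|^{1/2}\rho$ is continuous and positive, and $|z|^{-1/2}|dz|^2=\frac{16}9|d\zeta|^2$. Hence $g=e^v|d\zeta|^2$ with $v$ continuous. By \eqref{gauss}, $\Delta_\zeta v$ is bounded on a punctured disc. The singularity is therefore removable, and $v$ is smooth by elliptic regularity.

Thus $(g,C)$ is smooth on $X$ and determines a horizontal lift $x:X\to S^5$ of a minimal Lagrangian immersion. In the metric $g$, the triangle $T$ has area $a$, geodesic sides, and angles $\pi/4,\pi/3,\pi/3$ at $P_1,P_2,P_3$.

By uniqueness of $x$, there is a homomorphism $R:W\to U(3)$ with $x\circ w=R(w)x$. At a point of $S_i$, the map $R(s_i)$ fixes $x$ and the tangent to $S_i$, and it reverses the conormal. So $R(s_i)=I-2n_in_i^*$ for a unit vector $n_i$, and
\begin{equation}\label{bc}
n_i^*x=0,\qquad\partial_\nu x\in\C n_i\qquad\text{on }S_i .
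\end{equation}
The angles of $T$ show that $(n_1,n_2,n_3)$ is admissible. Let $\delta=\delta(a,h)$ be its Gram determinant.

The unit vector $v_i=x(P_i)$ is orthogonal to $n_k$ for $k\ne i$. Computing the cofactors of \eqref{gram} gives
\begin{equation}\label{vertices}
|v_1^*v_2|^2=|v_1^*v_3|^2=1-\tfrac83\delta,\qquad|v_2^*v_3|^2=1-\tfrac{16}9\delta,\qquad\det(v_i^*v_k)=\tfrac{32}9\delta^2 .
\end{equation}
These formulas also hold when $\delta=0$, since the $v_i$ are then proportional.

\begin{lemma}\label{lem:cont}
If we set $\delta=0$ when $a=0$, then $\delta$ is continuous on $\mathcal C$.
\end{lemma}

\begin{proof}
Along $S_1$, parametrized by $g$-arclength, \eqref{frame} gives
\[
\ddot x=-x\pm i\tau(a\rho)^{-3/2}\dot x .
\]
The number $\tau$ and the positive function $\rho|_{S_1}\in C(S_1)$ depend continuously on $(a,h)$. So $|v_2^*v_3|$, and hence $\delta$, is continuous where $a>0$. Also $\rho|_{S_1}$ is bounded uniformly for $h\in\mathcal B$. Therefore $\frac{16}9\delta\le\operatorname{length}_g(S_1)^2=O(a)$.
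\end{proof}

\begin{lemma}\label{lem:area}
If $(a,h)\in\mathcal C$, $a>0$ and $\delta\le\delta_*$, then $a<a_0$.
\end{lemma}

\begin{proof}
Consider the space and the Hermitian form
\[
H=\{f\in H^1(T;\C^3):n_i^*f=0\text{ on }S_i\text{ for }i=1,2,3\},\qquad Q(f)=E(f)-2a\int\rho|f|^2 .
\]
By \eqref{bc} and $\Delta_gx=-2x$, the map $x|_T$ belongs to $H$ and lies in the radical of $Q$. We first show that $Q\ge0$.

The matrix $\sum n_in_i^*$ has the same eigenvalues as $\Gamma$, namely the roots of $t(t-1)(t-2)=\delta$. Since $0\le\delta<0.099$, two of them exceed $0.9$. Let $e$ be an eigenvector for the remaining one, and put $H_0=\{f\in H:e^*y(f)=0\}$. For $f\in H_0$ and $y=y(f)$, we have $n_i^*m_i=0$ and hence
\[
0.9|y|^2\le\sum|n_i^*y|^2\le\sum|m_i-y|^2 .
\]
Lemma \ref{lem:sides} and Cauchy--Schwarz now give
\[
\Bigl|\int f\Bigr|^2\le\Bigl(\frac1{1.8\sqrt3}+\frac1{12\sqrt3}\Bigr)E(f)\le0.37E(f).
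\]
By Lemma \ref{lem:fourier}, $\|f\|_4^2\le1.48E(f)$. By \eqref{rho}, $\int\rho|f|^2\le\|\rho\|_2\|f\|_4^2\le2E(f)$. Since $4a<1$, the form $Q$ is positive definite on $H_0$. So $x\notin H_0$ and $H=H_0\oplus\C x$. Thus $Q\ge0$ on $H$.

Change the phases of $v_2,v_3$ so that $v_1^*v_2$ and $v_1^*v_3$ are positive. From \eqref{vertices} and $\delta\le\delta_*$ we get
\[
|v_1-v_2|^2=|v_1-v_3|^2=2-2\sqrt{1-8\delta/3}<0.132,\qquad
|v_2-v_3|^2=\frac{16\delta(1-2\delta)}{9-24\delta}<0.088 .
\]
Let $t_1,t_2,t_3$ be the barycentric coordinates on $T$. The affine map $f=\sum t_iv_i$ belongs to $H$, and
\[
E(f)=\frac1{2\sqrt3}\sum_{i<k}|v_i-v_k|^2<0.1017 .
\]
With $s=t_2+t_3$,
\[
|f|^2=1-\sum_{i<k}t_it_k|v_i-v_k|^2\ge1-0.132s(1-s)-0.022s^2>0.96 .
\]
So $Q(f)\ge0$ gives $a\le0.1017/1.92<0.053$.
\end{proof}

\subsection{Closing the surface}
On $\mathcal C$ we have $\delta=0$ where $a=0$. By Lemma \ref{lem:area}, $\delta>\delta_*$ where $a=a_0$. Since $\mathcal C$ is connected, Lemma \ref{lem:cont} gives a point $(a,h)\in\mathcal C$ with $\delta=\delta_*$ and $0<a<0.053$. Fix such a point.

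Let $W_0$ be the kernel of the homomorphism $W\to G$, $s_i\mapsto r_i$. The stabilizers of edges and vertices of $X$ inject into $G$, so $W_0$ acts freely. By Lemma \ref{lem:group}, $R(W_0)$ consists of scalar matrices. Hence $[x]$ descends to a $G$-equivariant minimal Lagrangian immersion
\[
\Sigma=X/W_0\longrightarrow\CP^2 .
\]
The closed connected surface $\Sigma$ consists of $360$ triangles $wT$, $w\in G$. Therefore
\[
\chi(\Sigma)=(45+60+60)-540+360=-15,\qquad\Area(\Sigma)=360a<19.08 .
\]
It is nonorientable, because $(s_1s_2s_3)^5\in W_0$ reverses the orientation of $X$.

\section{The surface is Hamiltonian stable}

Let $\mathcal F$ be the span of the eigenfunctions of $(\Sigma,g)$ with eigenvalue at most $6$. The map $A\mapsto f_A$ is nonzero and $G$-equivariant, so it is injective by Lemma \ref{lem:group}. Thus $\mathcal F$ contains the constants and an eight-dimensional space of eigenfunctions with eigenvalue $6$. It remains to show that $\dim\mathcal F\le9$.

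Suppose that $\dim\mathcal F\ge10$. For $f\in\mathcal F$ define $y,z\in\R^G$ by
\[
y_w=y(f|_{wT}),\qquad z_w=\int_{wT}f .
\]
Let $M$ act on $\R^G$ by $(My)_w=\sum_iy_{wr_i}$. By Lemma \ref{lem:graph}, we can choose $f\ne0$ so that $y$ is orthogonal to all eigenvectors of $M$ with eigenvalue greater than $2.74$. Summing over the $540$ edges of $\Sigma$, we then have
\[
\sum_{\text{edges}}(y_w-y_{wr_i})^2=\langle y,(3-M)y\rangle\ge0.26|y|^2 .
\]
Adjacent triangles give the same mean $m$ on their common side, and
\[
(m-y_w)^2+(m-y_{wr_i})^2\ge\tfrac12(y_w-y_{wr_i})^2 .
\]
Let $E$ be the Dirichlet integral of $f$ over $\Sigma$. Summing Lemma \ref{lem:sides} over the triangles gives
\[
E\ge0.26\sqrt3\,|y|^2+12\sqrt3\,|y-z|^2 .
\]
By Lemma \ref{lem:fourier} and Cauchy--Schwarz, the flat integral of $f^2$ satisfies
\begin{equation}\label{flat}
\int_\Sigma f^2\le|z|^2+0.132E\le\Bigl(\frac1{0.26\sqrt3}+\frac1{12\sqrt3}+0.132\Bigr)E\le2.401E .
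\end{equation}

We now pass to the measure $dA_g$, which is $a\rho$ times the flat measure. Normalize $f$ so that $\int_\Sigma f^2\,dA_g=1$. Since $f\in\mathcal F$, we have $E\le6$ and $\|\Delta_gf\|_{L^2(g)}\le6$. Hence
\[
\int_\Sigma|\Delta_g(f^2)|\,dA_g\le2E+2\|\Delta_gf\|_{L^2(g)}\le24 .
\]
By Lemma \ref{lem:fourier} and \eqref{rho}, we can add a constant to $\cG(\rho-1)$ to obtain a function $\psi$ with
\[
|\psi|\le\tfrac12\cdot0.634\cdot0.51<0.162 .
\]
Extend $\psi$ to a $G$-invariant function on $\Sigma$. It is continuous and lies in $H^1(\Sigma,g)$. Use the weak Neumann equation on each triangle, and then conformal invariance:
\[
\int_\Sigma(\rho-1)f^2=\int_\Sigma\nabla\psi\cdot\nabla(f^2)=-\int_\Sigma\psi\,\Delta_g(f^2)\,dA_g\le24\cdot0.162 .
\]
Adding \eqref{flat}, we find
\[
\frac1a=\int_\Sigma\rho f^2\le6\cdot2.401+24\cdot0.162=18.294 .
\]
But $1/a>1/0.053>18.8$. This contradiction proves $\lambda_1=\dots=\lambda_8=6<\lambda_9$.

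\section{The surface is embedded}

We use the symmetry to sharpen the inequality of Montiel and Urbano \cite{MU} between area and multiplicity. The argument is in the spirit of linear programming bounds for designs.

Let $p\in\C^3$ be a unit vector such that $[p]$ has $N\ge1$ preimages in $\Sigma$. Put $s=1-|p^*x|^2$. From \eqref{Pi} and $\sum_k|p^*e_k|^2=s$ we get
\begin{equation}\label{s}
\Delta_gs=4-6s,\qquad|\nabla s|_g^2\le4s(1-s).
\end{equation}

The average of $\Pi^{\otimes3}$ over $(\Sigma,g)$ is an operator of trace $1$ on $\Sym^3\C^3$ that commutes with $G$. By Lemma \ref{lem:group} and Schur's lemma, it is $1/10$ times the identity. So it equals the corresponding average over $\CP^2$. Taking partial traces, the same holds for $\Pi^{\otimes2}$ and $\Pi$. Thus the averages of $|p^*x|^{2k}$ for $k=1,2,3$ are $\frac13,\frac16,\frac1{10}$. Equivalently,
\begin{equation}\label{moments}
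\text{the averages of }s,\ s^2,\ s^3\text{ over }\Sigma\text{ are }\tfrac23,\ \tfrac12,\ \tfrac25 .
\end{equation}

Let $\varphi(s)=-\log s-6s^2+\frac83s^3$. Then $\varphi''(s)=(1-2s)^2(1+4s)/s^2\ge0$. Where $s>0$, \eqref{s} therefore gives
\[
\Delta_g\varphi(s)\le(4-6s)\varphi'(s)+4s(1-s)\varphi''(s)=2-96s+216s^2-112s^3 .
\]
Near each preimage of $[p]$, the smooth function $s$ equals $r^2+O(r^3)$, where $r$ is the intrinsic distance to that preimage. Remove discs of radius $\varepsilon$ around the preimages, integrate, and let $\varepsilon\to0$. Each disc contributes $4\pi$ to the left side. By \eqref{moments},
\[
4\pi N\le\Bigl(2-64+108-\frac{224}5\Bigr)\Area(\Sigma)=\frac65\Area(\Sigma)<23<8\pi .
\]
Hence $N=1$. The immersion is injective, so it is an embedding. This completes the proof of Theorem B. \qed

\end{document}
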